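\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Almost sure growth of the Sobolev energy for the 2D NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic NLS on the two-dimensional torus with data drawn from the Gaussian measure $\mu_s$ of covariance $(1-\Delta)^{-s}$. For $1<s<\frac32$ and almost every datum, the increment $\|u(t)\|_{H^s}^2-\|u(0)\|_{H^s}^2$, defined by removing a frequency cutoff, is unbounded above. Its running maximum grows at least like a power of time, and the power tends to $2$ as $s\to1$. In the same range, no invariant probability measure has an $L^p$ density, $p>1$, with respect to $\mu_s$. For $s>2$, we show that the stretched exponential bound of Sun--Tzvetkov on the transported densities has the optimal form.
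\end{abstract}

\maketitle

\section{Introduction}

\subsection{Growth of Sobolev norms for NLS}
This article concerns the long time behaviour of the defocusing cubic Schr\"odinger equation on $\T^2=\R^2/(2\pi\Z)^2$,
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad u|_{t=0}=\phi .
\end{equation}
It conserves the mass and the energy $H[u]=\frac12\int|\nabla u|^2+\frac14\int|u|^4$. For every $\sigma>0$, it is well-posed in $H^\sigma$, locally by Bourgain \cite{Bo93} and globally by Herr--Kwak \cite[Theorem 1.1]{HK}. We denote the flow by $\Phi_t$, and write $u=\sum u_k\e^{ik\cdot x}$, $\|u\|_{H^s}^2=\sum\jp k^{2s}|u_k|^2$ and $\jp k=(1+|k|^2)^{1/2}$.

Bourgain \cite{Bo00} asked whether the $H^s$ norm of a solution, $s>1$, can be unbounded in time. Arbitrarily large finite growth was found in \cite{CKSTT} and developed in \cite{GK,Hani,GHHMP}. Unbounded orbits were constructed on $\R\times\T^2$ in \cite{HPTV}, and on $\T^2$ in a recent preprint of Chen \cite{Chen}. These works use carefully designed data.

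Wave turbulence theory predicts a transfer to high frequencies for \emph{typical} data. Its rigorous derivations, such as \cite{DH}, take place in a limit of large box and weak coupling. For a fixed torus and a fixed Gaussian ensemble, we know of no earlier result giving unbounded growth for almost every solution of \eqref{NLS}. We prove one here.

\subsection{Growth for random initial data}
Let $\mu_s$ be the law of
\[
\phi^\omega(x)=\sum_{k\in\Z^2}\frac{g_k(\omega)}{\jp k^s}\e^{ik\cdot x},
\]
where the $g_k$ are independent standard complex Gaussians, $\E|g_k|^2=1$. Almost surely $\phi^\omega\in H^\sigma$ exactly for $\sigma<s-1$. In particular, the Sobolev energy $\|u\|_{H^s}^2$ attached to $\mu_s$ is infinite, and we work with its increment. Fix a smooth function $\chi:\R^2\to[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $u(t)=\Phi_t\phi$ and dyadic $N$, set
\[
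\Sigma_N(t)=\sum_k\chi(k/N)\jp k^{2s}\big(|u_k(t)|^2-|\phi_k|^2\big).
\]
Let $T_*(\phi)\in[0,\infty]$ be the supremum of the $T$ for which $\Sigma_N$ converges uniformly on $[0,T]$. The limit $\Sigma$ is continuous on $[0,T_*)$, and gives a meaning to $\|u(t)\|_{H^s}^2-\|\phi\|_{H^s}^2$.

\begin{thm}\label{thm:growth}
Let $1<s<\frac32$ and
\[
\gamma=\frac12+\frac{16(s-1)}{3-2s}.
\]
There exist $C,c>0$, depending only on $s$ and $\chi$, such that the following holds for $\mu_s$-almost every $\phi$. We have $T_*>0$, and for every sufficiently large $h$ there is a time $t_h<T_*$ with
\[
t_h\le Ch^\gamma,\qquad \Sigma(t_h)=h,\qquad |\Sigma_N(t_h)-h|\le1\quad\text{for all }N\ge h^C .
\]
In particular, for all sufficiently large $T$,
\[
\sup_{0\le t<\min(T,T_*)}\Sigma(t)\ge c\,T^{1/\gamma}.
\]
On the other hand, large negative increments are exponentially unlikely: for all $t,h>0$,
\begin{equation}\label{onesided}
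\mu_s\big(t<T_*,\ \Sigma(t)\le-h\big)\le \e^{-h}.
\end{equation}
\end{thm}

\begin{rem}
The exponent $1/\gamma$ tends to $2$ as $s\to1$. Heuristically, the frequencies of size $N$ contribute $\min(t^2N^{4-4s},N^2)$ to $\Sigma(t)$. This suggests the rate $t^{2/(2s-1)}$, whose exponent has the same limit.
\end{rem}

\begin{rem}
We prove no upper bound on $\Sigma$. In particular, we do not prove that $T_*=\infty$, nor that the growth holds along all times. The data have infinite energy, so the theorem is a statistical counterpart of Bourgain's question and says nothing about individual $H^s$ solutions. The restriction $s<\frac32$ is that of our method.
\end{rem}

\subsection{Long time behaviour of the transported measures}
The transport of Gaussian measures by dispersive flows has been studied since the work of Tzvetkov \cite{Tz}. For $s>2$, Sun--Tzvetkov \cite{ST} and Tolomeo--Visciglia \cite{TV} proved that $\mu_s$ is quasi-invariant under \eqref{NLS}. After an energy cutoff and a suitable weight, \cite{ST} bounds the $L^p$ norms of the densities by $C\exp(C|t|^{C_0})$, and deduces a global nonlinear smoothing effect.

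These results leave open whether the densities really grow. A better weight could conceivably make the measure invariant. This happens for $s=1$, after Wick ordering, with the Gibbs measure \cite{Bo96}. On the circle it also happens for higher integer values of $s$ \cite{Zh}. Our second theorem rules it out for $1<s<\frac32$, with a bound which is uniform over all weights.

\begin{thm}\label{thm:density}
Let $1<s<\frac32$, $0<\sigma<s-1$ and $T>0$. Let $\rho$ be any probability measure on $H^\sigma$ such that $(\Phi_t)_*\rho=f_t\,\mu_s$ for $0\le t\le T$. Then
\begin{equation}\label{entropy}
\sup_{0\le t\le T}\Big(\int f_t\log^4(\e+f_t)\,d\mu_s\Big)^{\frac14}\ge c(s)\,T^{1/\gamma}.
\end{equation}
For every $p>1$, it follows that $\sup_{t\le T}\|f_t\|_{L^p(d\mu_s)}\ge c\exp(cT^{1/\gamma})$ with $c=c(s,p)>0$. In particular, \eqref{NLS} has no invariant probability measure $f\mu_s$ with $f\log^4(\e+f)\in L^1(d\mu_s)$.
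\end{thm}

In the range of \cite{ST}, a simpler argument based on rare events gives a lower bound for the densities.

\begin{prop}\label{prop:rare}
Let $s>2$ and $\Lambda>0$, and let $f_t$ be the density of $(\Phi_t)_*(\mathbf 1_{H\le\Lambda}\,\mu_s)$ with respect to $\mu_s$. There is $c>0$ such that $\|f_t\|_{L^2(d\mu_s)}\ge\exp(ct^{s-1})$ for all large $t$.
\end{prop}

\begin{rem}
On $\{H\le\Lambda\}$, the weight of \cite{ST} and its inverse have moments of all orders. By H\"older's inequality, the exponent $C_0$ above must therefore depend on $s$, with $C_0\ge s-1$.
\end{rem}

The main difficulty in Theorem \ref{thm:growth} is that we know nothing about the low frequencies over long times. We avoid it by a dichotomy. As long as $\Sigma\le h$, the law of the solution is at most $\e^h\mu_s$, so Gaussian estimates remain available. We then construct an observable of size $O(1)$, at a frequency $N$ polynomial in $h$, whose time derivative is a positive constant up to a smaller fluctuation. Such an observable cannot stay in its Gaussian range for long, so $\Sigma$ must reach $h$.

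Several ideas come from earlier work. The relation between $\Sigma$ and the density is used in \cite{DeTs}, and underlies the fluctuation theorem \cite{ES}, of which \eqref{onesided} is an instance. Coe--Tolomeo \cite{CoTo} used the concentration of a second time derivative to prove singularity of transported measures for the Szeg\H{o} equation; see \cite{Coe} for singularity results on critical and supercritical NLS. Here the drift tends to zero with the frequency, and has to be extracted from fluctuations of order one. This is done by an averaging lemma, which uses the chaos decomposition of the generator in the spirit of \cite{GP}. The cancellation at the end of Section \ref{sec:energy} is the one found in \cite{ST3,ST}.

\section{Modified energy and an observable with a drift}\label{sec:main}

Except in Section \ref{sec:rare}, we fix $1<s<\frac32$. Implicit constants may depend on $s$, on $\chi$, on the degrees of the polynomials and on an arbitrarily small $\epsilon>0$. They never depend on the truncation $M$.

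\subsection{The truncated system}
Let $\pi_M$ be the projection onto $|k|\le M$, and let $u^M$ solve
\begin{equation}\label{NLSM}
i\partial_tu^M+\Delta u^M=\pi_M(|u^M|^2u^M),\qquad u^M(0)=\pi_M\phi .
\end{equation}
The contraction argument of \cite{Bo93} applies to \eqref{NLSM} uniformly in $M$. Together with \cite{HK}, it gives the usual approximation property: for $\phi\in H^\sigma$, $\sigma>0$, and $T<\infty$,
\begin{equation}\label{approx}
u\in L^4([0,T]\times\T^2),\qquad u^M\to u\quad\text{in }C([0,T];L^2).
\end{equation}

We use $g_k=\jp k^su_k$, $|k|\le M$, as coordinates. Let $\cP_d$ be the space of polynomials of degree at most $d$ in $(g_k,\bar g_k)$ which are invariant under $u\mapsto\e^{i\theta}u$. We write $\|P\|_q$ for the norm in $L^q(d\mu_s)$, and $\|P\|=\|P\|_2$. Hypercontractivity \cite{Jan} reads
\begin{equation}\label{hyper}
\|P\|_q\lesssim q^{d/2}\|P\|,\qquad P\in\cP_d,\quad q\ge2.
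\end{equation}
Let $\cL:\cP_d\to\cP_{d+2}$ be the derivative along \eqref{NLSM}, so that $\frac d{dt}P(u^M)=(\cL P)(u^M)$.

\subsection{The two key estimates}
Put $\chi_1=\chi$ and $\chi_N=\chi(\cdot/N)-\chi(2\cdot/N)$ for dyadic $N\ge2$, and let
\[
E_N=\sum_{|k|\le M}\chi_N(k)|g_k|^2 .
\]

\begin{prop}[Modified energy]\label{prop:energy}
Let $\kappa=(s-1)/3$. For all $M$ and all dyadic $N$, there are real $R_N\in\cP_4$ and $Q_N\in\cP_6$ such that
\[
\cL(E_N-R_N)=Q_N,\qquad \|R_N\|+\|Q_N\|\lesssim N^{-\kappa},\qquad\|\cL R_N\|\lesssim N^{2s}.
\]
\end{prop}

\begin{prop}[Drift]\label{prop:drift}
Let $N$ be a large integer. There are a number $D_N\sim N^{2-2s}$ and real polynomials $G\in\cP_4$, $Y\in\cP_6$ in the modes $|k|\le N^2$ with the following properties. For every $M\ge N^2$,
\begin{equation}\label{drift}
\cL(G-Y)=D_N+Z,\qquad Z\in\cP_8,\qquad\|Y\|+\|Z\|\lesssim N^{\frac12-s}.
\end{equation}
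Moreover $\|G\|_q\lesssim q^{1/2}+q^2N^{-3/2}$ for all $q\ge2$.
\end{prop}

Given $h\ge1$, we shall use Proposition \ref{prop:drift} with $N=\lceil Ah^{8/(3-2s)}\rceil$, where $A$ is a large constant. Then
\begin{equation}\label{choice}
h^2N^{-\frac32}+h^3N^{\frac12-s}\lesssim1,\qquad h^4N^{\frac12-s}\lesssim A^{s-\frac32}D_N,\qquad h^{\frac12}D_N^{-1}\lesssim_Ah^\gamma .
\end{equation}

\subsection{Lower bound for the transported density}
\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $h\ge1$ be the left side of \eqref{entropy}, which we may assume finite, and choose $N$ as above. The polynomial $Z$ depends on $M$ only through finitely many Fourier coefficients of $|\pi_Mu|^2\pi_Mu$. It therefore converges in every $L^q(d\mu_s)$ as $M\to\infty$, and its limit, still denoted by $Z$, satisfies $\|Z\|_q\lesssim q^4N^{1/2-s}$. Along \eqref{NLS} we have
\begin{equation}\label{integrated}
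TD_N=(G-Y)(u(T))-(G-Y)(u(0))-\int_0^TZ(u(t))\,dt .
\end{equation}
We integrate against $\rho$. By Lemma \ref{lem:moment}, \eqref{hyper} and \eqref{choice},
\[
TD_N\le Ch^{1/2}+CA^{s-\frac32}\,TD_N .
\]
For $A$ large, this gives $T\lesssim h^\gamma$, which is \eqref{entropy}. Finally, $\int_{f>\e^x}f\,d\mu_s\le\e^{-(p-1)x}\|f\|_p^p$ for every density $f$. Hence $h\lesssim_p1+\sup_{t\le T}\log\|f_t\|_p$.
\end{proof}

\section{Wick notations and preliminary estimates}

Set $\lambda_k=\jp k^{2s}$ and $n_k=\lambda_k^{-1}$. Since $s>1$,
\begin{equation}\label{nk}
\sum_kn_k<\infty,\qquad\sum_{|k|>L}n_k\lesssim L^{2-2s},\qquad\sum_kn_kn_{p-k}\lesssim n_p .
\end{equation}
Let $\Gamma$ be the set of $\vec k=(k_1,\dots,k_4)$ with $|k_j|\le M$ and $k_1-k_2+k_3-k_4=0$. With $\iota_j=(-1)^{j-1}$ and $J\subset\{1,2,3,4\}$, define
\[
\Omega=\sum_{j=1}^4\iota_j|k_j|^2,\qquad\psi_J=\sum_{j\in J}\iota_j\lambda_{k_j},\qquad\psi=\psi_{\{1,2,3,4\}},
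\]
and put $n_{\vec k}=\prod_jn_{k_j}$ and $u_{\vec k}=u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}$. On $\Gamma$, we have $\Omega=2(k_1-k_2)\cdot(k_1-k_4)$.

\subsection{Wick monomials and the generator}
Write $g_k^+=g_k$, $g_k^-=\bar g_k$ and $\partial_k^\pm=\partial/\partial g_k^\pm$. The adjoint of $\partial_k^\pm$ in $L^2(d\mu_s)$ is $c_k^\pm=g_k^\pm-\partial_k^\mp$. A \emph{Wick monomial} is
\[
{:}g_{k_1}^{\varsigma_1}\cdots g_{k_r}^{\varsigma_r}{:}\ =c_{k_1}^{\varsigma_1}\cdots c_{k_r}^{\varsigma_r}1,\qquad\varsigma_j=\pm .
\]
We call the pairs $(k_j,\varsigma_j)$ its \emph{legs}, $\sum\varsigma_jk_j$ its \emph{momentum}, and $\sum\varsigma_j|k_j|^2$ its \emph{phase}. The operator $c_k^\varsigma$ creates a leg $(k,\varsigma)$, and $\partial_k^\varsigma$ removes one. Distinct Wick monomials are orthogonal, with norms between $1$ and $\sqrt{r!}$; see \cite{Jan}. If no frequency occurs with both signs, the Wick product is the ordinary product.

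For a polynomial $X$, let $X^\nu$ be its component of phase $\nu\in\Z$. Write $\cL=\cL_0+\cL_1$, where $\cL_0$ comes from the linear flow, so that $\cL_0X^\nu=-i\nu X^\nu$. Setting $\cS X=\sum_{\nu\ne0}i\nu^{-1}X^\nu$, we obtain the normal form identity
\begin{equation}\label{NF}
X=\cL\cS X+X^0-\cL_1\cS X .
\end{equation}

\begin{lem}
On $\cP_d$, we have
\begin{equation}\label{generator}
\cL_1=\frac i2\sum_{\emptyset\ne J\subset\{1,2,3,4\}}\ \sum_{\vec k\in\Gamma}\psi_J\,n_{\vec k}^{1/2}\prod_{l\notin J}c_{k_l}^{\iota_l}\prod_{j\in J}\partial_{k_j}^{-\iota_j}.
\end{equation}
\end{lem}

\begin{proof}
We have $\cL_1=-i\sum_\Gamma u_{k_1}\bar u_{k_2}u_{k_3}\partial_{u_{k_4}}+\text{c.c.}$ By symmetry, this equals
\[
\frac i2\sum_\Gamma n_{\vec k}^{1/2}\sum_{j=1}^4\iota_j\lambda_{k_j}\Big(\prod_{l\ne j}g_{k_l}^{\iota_l}\Big)\partial_{k_j}^{-\iota_j}.
\]
Substitute $g^\iota=c^\iota+\partial^{-\iota}$ and move the derivatives to the right. The commutators add up to a multiple of $\sum_k(u_k\partial_{u_k}-\bar u_k\partial_{\bar u_k})$, which vanishes on $\cP_d$. The remaining terms give \eqref{generator}.
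\end{proof}

The term $(J,\vec k)$ of \eqref{generator} removes $|J|$ legs and creates $4-|J|$ legs. It preserves the momentum and the invariance under $u\mapsto \e^{i\theta}u$, and it shifts the phase by $\Omega$.

\subsection{The bounded part of the generator}
Fix $J$, and replace the coefficient in \eqref{generator} by a general $a(\vec k)$. On each Wiener chaos, the resulting operator applies the matrix $a$ to $|J|$ slots of a symmetric tensor and then symmetrizes. This matrix is block diagonal with respect to $p=\sum_{j\in J}\iota_jk_j$. Bounding each block by its Hilbert--Schmidt norm, we see that the operator norm on $\cP_d$ is
\begin{equation}\label{block}
\lesssim\ \sup_p\Big(\sum_{\vec k\in\Gamma:\ \sum_{j\in J}\iota_jk_j=p}|a(\vec k)|^2\Big)^{1/2}.
\end{equation}
If $j\in J$ and $l\notin J$, then $k_j$ and $k_l$ are determined by $p$ and the other two frequencies. Hence \eqref{block} is $O(1)$ for the coefficient
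\[
b_{jl}(\vec k)=\prod_{r\ne j,l}\jp{k_r}^{-s}.
\]
Say that the term $(J,\vec k)$ is \emph{$\eta$-regular} if $|J|\le3$ and $\max_{l\notin J}\jp{k_l}\ge\eta\max_{j\in J}\jp{k_j}$. Every term with $|J|=1$ is $\frac13$-regular.

\begin{lem}\label{lem:bounded}
Let $\cA$ be the sum of any collection of terms of \eqref{generator}, acting on $\cP_d$.
\begin{itemize}
\item[(i)] If all these terms are $\eta$-regular, then $\|\cA\|\lesssim\eta^{-s}$.
\item[(ii)] If each of them removes exactly two legs, of opposite signs and of size at most $N\ge2$, then $\|\cA\|\lesssim(\log N)^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), let $j$ and $l$ realize the two maxima. Then $|\psi_J|n_{\vec k}^{1/2}\lesssim\eta^{-s}b_{jl}$. For (ii), by \eqref{nk}, the sum in \eqref{block} is at most a constant times
\[
n_p\sum_{|k|\le N}\frac{(\lambda_k-\lambda_{k-p})^2}{\lambda_k\lambda_{k-p}} .
\]
The summand is $O(\lambda_p(n_k+n_{k-p}))$ for $|k|\le2\jp p$, and $O(|p|^2/|k|^2)$ otherwise. The total is $O(\log N)$.
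\end{proof}

\section{Weighted counting bounds and averaging}

We use two classical facts. If $k+k'$ and $|k|^2+|k'|^2$ are given, there are $O(N^\epsilon)$ choices of $k,k'$ of size $O(N)$, by the divisor bound. If $0<|p|\lesssim N$, a line orthogonal to $p$ contains $O(N\gcd(p)/|p|)$ lattice points of size $O(N)$. Here $\gcd(p)$ is the greatest common divisor of the coordinates, and
\begin{equation}\label{gcd}
\sum_{0<|p|\le P}\gcd(p)\lesssim P^2\log(2P).
\end{equation}

\begin{lem}[Counting estimate]\label{lem:count}
Assume that $|\lambda_k'|\lesssim\lambda_k$ and $|\lambda_k'-\lambda_l'|\lesssim|k-l|(\jp k+\jp l)^{2s-1}$, and let $\psi'=\sum_j\iota_j\lambda'_{k_j}$. Uniformly in $\nu$,
\[
\sum_{\vec k\in\Gamma,\ \Omega=\nu,\ \max_j\jp{k_j}\sim N}|\psi'|^2n_{\vec k}\lesssim N^\epsilon .
\]
If the sum is further restricted to $\max(|k_1|,|k_3|)>L$ and $\max(|k_2|,|k_4|)>L$, where $1\le L\lesssim N$, the bound improves to $N^\epsilon L^{2-2s}$.
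\end{lem}

\begin{proof}
By symmetry, we may assume that $|k_1|$ is the largest frequency, and that either $|k_3|$ or $|k_2|$ is at least $|k_1|/3$.

In the first case, $|\psi'|^2n_{k_1}n_{k_3}\lesssim1$, and there are $O(N^\epsilon)$ choices of $(k_1,k_3)$ for given $k_2,k_4$. We sum $n_{k_2}n_{k_4}$ by \eqref{nk}.

In the second case, let $p=k_1-k_2=k_4-k_3$. Then $|\psi'|^2n_{k_1}n_{k_2}\lesssim|p|^2N^{-2}$. For given $k_3\ne k_4$, the point $k_1$ lies on a line orthogonal to $p$. By \eqref{nk} and \eqref{gcd}, the contribution is at most a constant times
\[
N^{-1}\sum_{0<|p|\lesssim N}n_p|p|\gcd(p)\lesssim N^{2-2s}\log(2N).\qedhere
\]
\end{proof}

The next lemma shows that, modulo a total derivative, a polynomial is controlled by its largest phase component. Set
\[
[X]=\sup_\nu\|X^\nu\|.
\]

\begin{lem}[Averaging]\label{lem:average}
Let $X\in\cP_d$ involve only modes with $\jp k\le K$. There are $Y\in\cP_d$ and $Z\in\cP_{d+2}$ such that
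\[
X=\cL Y+Z,\qquad\|Y\|+\|Z\|\lesssim K^\epsilon[X].
\]
The polynomial $Y$ involves no mode larger than the largest mode of $X$, and, for given $X$, it does not depend on $M$.
\end{lem}

\begin{proof}
Let $\delta=\epsilon/4$ and $\eta=\min(\frac14,K^{-\delta})$. Write $\cL_1=\cB+\cN$, where $\cB$ is the sum of the $\eta$-regular terms. By Lemma \ref{lem:bounded}, $\|\cB\|\lesssim K^{\epsilon/2}$. A term of $\cN$ removes at least two legs and creates at most two. Each created leg is smaller than $\eta$ times the largest removed one. Thus $\cN$ increases neither the degree nor the largest frequency.

\smallskip\noindent$\bullet$ \textbf{Step 1: bound at a fixed phase.}
Let $\cN^\nu$ be the part of $\cN$ with $\Omega=\nu$. If $k_j$ is the largest removed frequency, then
\[
|\psi_J|n_{\vec k}^{1/2}\le|\psi|n_{\vec k}^{1/2}+\sum_{l\notin J}\lambda_{k_l}n_{\vec k}^{1/2}\le|\psi|n_{\vec k}^{1/2}+\sum_{l\notin J}b_{jl}.
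\]
By \eqref{block} and Lemma \ref{lem:count}, $\|\cN^\nu\|\lesssim_{\epsilon'}K^{\epsilon'}$ on the polynomials considered, for every $\epsilon'>0$. Their phases are at most $dK^2$ in modulus, so
\begin{equation}\label{step}
[\cN\cS X]\le\sup_{\nu'}\sum_{0<|\nu|\le dK^2}\frac{\|\cN^{\nu'-\nu}X^\nu\|}{|\nu|}\lesssim_{\epsilon'}K^{2\epsilon'}[X].
\end{equation}

\noindent$\bullet$ \textbf{Step 2: nilpotency.}
Give a leg of frequency $k$ the rank $r=\lfloor\log\jp k/\log\eta^{-1}\rfloor\le1/\delta$. Give a Wick monomial the weight $\sum3^r$, summed over its legs. A term of $\cN$ removes a leg of some rank $r$ and creates at most two legs, of rank at most $r-1$. It therefore lowers the weight by at least one. Since $\cS$ is diagonal, $(\cN\cS)^nX=0$ for $n>d\,3^{1/\delta}$.

\smallskip\noindent$\bullet$ \textbf{Step 3: iteration.}
Let $X_n=(-\cN\cS)^nX$. By \eqref{NF},
\[
X_n=\cL\cS X_n+X_n^0-\cB\cS X_n+X_{n+1}.
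\]
We take $Y=\sum_n\cS X_n$ and $Z=\sum_n(X_n^0-\cB\cS X_n)$. The number of terms is bounded independently of $K$. By orthogonality, $\|X_n^0\|+\|\cS X_n\|\lesssim[X_n]$. We conclude by \eqref{step}, with $\epsilon'$ small in terms of $d$ and $\delta$.
\end{proof}

\section{Modified energy estimate I: Dyadic energies}\label{sec:energy}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
The sequence $\lambda'_k=\chi_N(k)\lambda_k$ satisfies the assumptions of Lemma \ref{lem:count}, uniformly in $N$, and
\[
X:=\cL E_N=\frac i2\sum_\Gamma\psi'u_{\vec k}.
\]
Since $\psi'=0$ when $k_1\in\{k_2,k_4\}$, this is a sum of Wick monomials. From $|\psi'|\lesssim N^{2s}$ we get $\|X\|\lesssim N^{2s}$. We may therefore assume that $N$ is large. It suffices to write $X=\cL R+Q$ with $\|R\|+\|Q\|\lesssim N^{-\kappa}$, and to take real parts.

Let $L=N^{1/2}$. We split $X$ into three parts.

\smallskip\noindent$\bullet$ \textbf{Case 1: some $|k_j|>N^3$.}
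Bounding $n_{k_j}$ by $N^{-6s}$ and summing over the other three frequencies, we see that this part has norm $O(N^{-s})$. We put it in $Q$.

\smallskip\noindent$\bullet$ \textbf{Case 2: all $|k_j|\le N^3$, $\max(|k_1|,|k_3|)>L$ and $\max(|k_2|,|k_4|)>L$.}
By Lemma \ref{lem:count}, each phase component of this part has norm $O(N^\epsilon L^{1-s})$. Since $L^{1-s}=N^{-3\kappa/2}$, Lemma \ref{lem:average} gives the required decomposition.

\smallskip\noindent$\bullet$ \textbf{Case 3: two legs of the same sign have size at most $L$.}
Let $\Gamma_L=\{\vec k\in\Gamma:|k_2|,|k_4|\le L,\ \psi'\ne0\}$. On this set, $|k_1|\sim|k_3|\sim N$ and $\Omega\sim N^2$. By symmetry, the last part of $X$ equals
\[
\Re\sum_{\Gamma_L}i\psi'u_{\vec k}=\cL\Re V-\Re\cL_1V,\qquad V=-\sum_{\Gamma_L}\frac{\psi'}\Omega u_{\vec k},\qquad\|V\|\lesssim N^{-1}.
\]
As $\kappa<\frac14$, it remains to show that $\|\Re\cL_1V\|\lesssim N^{-1/4}$.

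Each monomial of $V$ has two high legs and two low legs. A term of \eqref{generator} which removes only low legs is $(2L)^{-1}$-regular. So is a term which removes exactly one high leg, since it must create a leg of size $\gtrsim N$. By Lemma \ref{lem:bounded}, these terms contribute $O(L^sN^{-1})=O(N^{-1/4})$.

Terms with $|J|\ge3$ produce monomials of degree at most two and of zero momentum, namely $1$ and ${:}|g_k|^2{:}$. Their coefficients are purely imaginary, so they do not contribute to the real part.

Finally, the terms which remove exactly the two high legs give
\begin{equation}\label{special}
-i\sum_{\substack{\vec l\in\Gamma\\|l_2|,|l_4|\le L}}\zeta(l_2,l_4)\,{:}u_{\vec l}{:}\,,\qquad
\zeta(l_2,l_4)=-\sum_{\substack{\vec k\in\Gamma_L\\k_2=l_2,\ k_4=l_4}}\frac{\psi'}\Omega(n_{k_1}+n_{k_3}).
\end{equation}
In the last sum $k_3=-k_1+O(L)$, so the summand is $2\chi_N(k_1)|k_1|^{-2}+O(LN^{-3})$. The constraint $|k_3|\le M$ excludes $O(LN)$ values of $k_1$. Hence $\zeta=\zeta_0+O(L/N)$, where $\zeta_0=O(1)$ is real and independent of $l_2,l_4$.

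The part of \eqref{special} with $\max(|l_1|,|l_3|)>L$ has norm $O(L^{-s})$. In the other part, replacing $\zeta$ by $\zeta_0$ costs $O(L/N)$. What is left is a purely imaginary multiple of ${:}\int|\pi_Lu|^4{:}$, and its real part vanishes.
\end{proof}

\section{Modified energy estimate II: The drift}

In this section we prove Proposition \ref{prop:drift}.

\subsection{Construction of the observable}
Let $I=\Z\cap[N,2N)$ and $I'=\Z\cap[3N,4N)$. We consider the $N^4$ rectangles
\[
\vec m=\big((a,b),(a',b),(a',b'),(a,b')\big),\qquad a,b\in I,\quad a',b'\in I'.
\]
Their vertices lie in $B=(I\cup I')^2$, and each point of $B$ is a vertex of $N^2$ of them. We have $\vec m\in\Gamma$, $\Omega(\vec m)=0$ and
\begin{equation}\label{geometry}
N\le|m_j|\le6N,\qquad|m_j\pm m_l|\ge N\quad(j\ne l).
\end{equation}
The drift comes from the positivity of
\begin{equation}\label{positive}
\psi(\vec m)=s(s-1)\int_{a^2}^{a'^2}\!\!\int_{b^2}^{b'^2}(1+x+y)^{s-2}\,dy\,dx\sim N^{2s}.
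\end{equation}

We first discard the vertices which resonate too strongly with low frequencies. For $m\in B$, let
\[
\beta(m)=\sum_{j\ne j',\ |j|,|j'|\le N/10}\frac{n_jn_{j'}}{\jp{(j-j')\cdot(m-j)}^2}.
\]
Take $\theta=\frac3{4s}\in(\frac12,1)$, and raise the sum to the power $\theta$ term by term. For $p=j-j'$, the count on lines gives $\sum_{m\in B}\jp{p\cdot(m-j)}^{-2\theta}\lesssim N\gcd(p)/|p|$. Also $\sum_j\jp j^{-3/2}\jp{j-p}^{-3/2}\lesssim|p|^{-1}$. By \eqref{gcd},
\[
\sum_{m\in B}\beta(m)^\theta\lesssim N\sum_{0<|p|\le N}\frac{\gcd(p)}{|p|^2}\lesssim N\log^2N.
\]
Consequently, all but $N^2/2$ points of $B$ satisfy
\begin{equation}\label{good}
\beta(m)\le C(N^{-1}\log^2N)^{4s/3}.
\end{equation}
Call these points \emph{good}. The set $\mathcal R$ of rectangles with four good vertices has at least $N^4/2$ elements. Define
\[
W=N^{-2}\sum_{\vec m\in\mathcal R}g_{m_1}\bar g_{m_2}g_{m_3}\bar g_{m_4},\qquad G=-\Im W.
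\]

Let $A_1,\dots,A_4$ be the $N\times N$ blocks of the matrix $(g_m\mathbf 1_{m\text{ good}})_{m\in B}$ which contain $m_1,\dots,m_4$ respectively. They are independent, and $W=N^{-2}\operatorname{tr}(A_1A_2^*A_3A_4^*)$. Given $A_2,A_3,A_4$, the variable $W$ is a centered Gaussian of variance at most $N^{-3}\prod_{j\ge2}\|A_j\|_{\rm op}^2$. The $L^q$ norm of $\|A_j\|_{\rm op}$ is $O(\sqrt N+\sqrt q)$; see \cite[Theorem 4.4.5]{Ver}. Hence $\|G\|_q\lesssim q^{1/2}(1+q/N)^{3/2}$, as claimed.

Since $\cL_0W=0$, we have $\cL W=X_1+X_2+X_3+X_4$, where $X_r$ is the contribution of the terms of \eqref{generator} with $|J|=r$.

\subsection{Terms removing at least two legs}
Four orderings $\vec k$ remove all the legs of a given rectangle, and each has $\psi(\vec k)=-\psi(\vec m)$. By \eqref{positive},
\[
X_4=-iD_N,\qquad D_N=2N^{-2}\sum_{\vec m\in\mathcal R}\psi(\vec m)\,n_{\vec m}^{1/2}\sim N^{2-2s}.
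\]
By conservation of momentum, $X_3$ is a combination of the ${:}|g_m|^2{:}$, $m\in B$. Its coefficients are $O(N^{-2}\cdot N^2\cdot N^{-2s})$, so $\|X_3\|\lesssim N^{1-2s}$.

In $X_2$, two vertices remain and two legs $l,l'$ are created. The total momentum of the latter is determined by the remaining vertices, and has size at least $N$ by \eqref{geometry}. Each rectangle contributes a coefficient $O(N^{-2}(n_ln_{l'})^{1/2})$, and $\sum n_ln_{l'}\lesssim N^{-2s}$ by \eqref{nk}. At most $N$ rectangles share two given vertices. By Cauchy--Schwarz,
\[
\|X_2\|^2\lesssim N\cdot N^4\cdot N^{-4}N^{-2s}=N^{1-2s}.
\]
To obtain \eqref{drift}, it now suffices to write $X_1=\cL Y+Z$ with $\|Y\|+\|Z\|\lesssim N^{1/2-s}$, and to take imaginary parts.

\subsection{Terms removing one leg}
The polynomial $X_1$ is obtained by replacing, inside the Wick product, one factor $g_m$ by
\[
-i\jp m^s\sum_{k_1-k_2+k_3=m}u_{k_1}\bar u_{k_2}u_{k_3},
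\]
or one factor $\bar g_m$ by the conjugate expression. The resulting monomial has phase $\pm\Omega(k_1,k_2,k_3,m)$. If we keep only some of the triples, the squared norm of the corresponding part is
\begin{equation}\label{X1}
\lesssim N^{-2}\sum_{m\text{ good}}\ \sum_{\text{triples kept}}\lambda_mn_{k_1}n_{k_2}n_{k_3}.
\end{equation}
We distinguish four cases, each excluding the previous ones.

\smallskip\noindent$\bullet$ \textbf{Case 1: $k_2\in\{k_1,k_3\}$.}
Here $g_m$ is replaced by $-ig_m(2\sum_l|u_l|^2-|u_m|^2)$. The first term cancels when summed over the four legs, two of which are conjugated. The second contributes $O(N^{-2s})$ to $Z$.

\smallskip\noindent$\bullet$ \textbf{Case 2: some $|k_j|>N^2$.}
The bound \eqref{X1} is $O(N^{2s}N^{-4s})$, and we put this part in $Z$.

\smallskip\noindent$\bullet$ \textbf{Case 3: $|k_2|>N/10$ or $\min(|k_1|,|k_3|)>N/10$.}
Fix the phase. If $|k_2|>N/10$, then $\lambda_mn_{k_2}\lesssim1$, and there are $O(N^\epsilon)$ choices of $(k_2,m)$ for given $k_1,k_3$. Otherwise $\lambda_mn_{k_1}n_{k_3}\lesssim N^{-2s}$, and there are $O(N^\epsilon)$ choices of $(k_1,k_3)$ for given $k_2,m$. In both situations \eqref{X1} is $O(N^{-2+\epsilon})$. Lemma \ref{lem:average} yields a decomposition with norms $O(N^{-1+2\epsilon})$, which suffices since $s<\frac32$.

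\smallskip\noindent$\bullet$ \textbf{Case 4: the remaining part $X'$.}
Up to exchanging $k_1$ and $k_3$, we have $(k_1,k_2,k_3)=(m+j'-j,j',j)$ with $j\ne j'$ and $|j|,|j'|\le N/10$. Then $\lambda_mn_{k_1}\lesssim1$ and $|\Omega|=2|(j-j')\cdot(m-j)|$. By \eqref{X1} and \eqref{good},
\begin{equation}\label{Xprime}
\|(X')^0\|^2+\|\cS X'\|^2\lesssim N^{-2}\sum_{m\text{ good}}\beta(m)\lesssim N^{-\frac{4s}3+\epsilon}.
\end{equation}
We claim that $\|\cL_1\cS X'\|\lesssim(\log N)^{1/2}\|\cS X'\|$. Each monomial of $\cS X'$ has two low legs $j,j'$ of opposite signs. It also has four high legs, which are those of a rectangle with one vertex moved by $j'-j$. Consider a term of \eqref{generator} which removes $r$ of the high legs.
\begin{itemize}
\item If $r=0$, it removes one low leg or both, and Lemma \ref{lem:bounded} applies.
\item If $1\le r\le3$, the signed sum of the corresponding vertices has size at least $N$, by \eqref{geometry}. The removed legs therefore have total momentum at least $3N/5$ in size. So the term creates a leg of size at least $N/5$, and it is $\frac1{100}$-regular.
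\item The case $r=4$ does not occur, because the high legs have total momentum $\pm(j-j')\ne0$.
\end{itemize}
This proves the claim. Since $\frac{2s}3>s-\frac12$, the required decomposition of $X'$ follows from \eqref{NF} and \eqref{Xprime}.

\smallskip
The polynomial $Y$ produced in Cases 3 and 4 involves only modes $|k|\le N^2$, and does not depend on $M$. This completes the proof of Proposition \ref{prop:drift}.\qed

\section{On the growth of the Sobolev energy}

\subsection{Almost sure growth}
\begin{proof}[Proof of Theorem \ref{thm:growth}]
Expectations are taken with respect to $\mu_s$. Let
\[
\Sigma^M(t)=\|u^M(t)\|_{H^s}^2-\|u^M(0)\|_{H^s}^2,\qquad\tau^M=\inf\{t\ge0:\Sigma^M(t)\ge h\},
\]
where $h\ge2+4s/\kappa$. The flow of \eqref{NLSM} preserves the Lebesgue measure, and the law of $\pi_M\phi$ has a density proportional to $\e^{-\|u\|_{H^s}^2}$. Hence, for every function $F\ge0$ of the modes $|k|\le M$,
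\begin{equation}\label{Liouville}
\E\big[F(u^M(t))\,\e^{-\Sigma^M(t)}\big]=\E F,\qquad\text{so that}\qquad\E\big[\mathbf 1_{t\le\tau^M}F(u^M(t))\big]\le\e^h\,\E F.
\end{equation}
In particular, $\|\mathbf 1_{t\le\tau^M}P(u^M(t))\|_h\le\e\|P\|_h$ for every polynomial $P$.

\smallskip\noindent$\bullet$ \textbf{Step 1: the level $h$ is reached.}
Choose $N$ as in \eqref{choice}, and let $M\ge N^2$. The identity \eqref{integrated} holds for $u^M$. Multiply it by $\mathbf 1_{T\le\tau^M}$ and take the $L^h$ norm. By \eqref{hyper} and \eqref{choice},
\[
TD_N\,\mu_s(\tau^M\ge T)^{1/h}\le Ch^{1/2}+CA^{s-\frac32}\,TD_N .
\]
Take $A$ large, and then $T_h=C_1h^\gamma$ with $C_1$ large. We obtain
\begin{equation}\label{hit}
\mu_s(\tau^M\ge T_h)\le\e^{-h}.
\end{equation}

\noindent$\bullet$ \textbf{Step 2: control of the high frequencies.}
Let $T>0$ and $\theta^M=\min(T,\tau^M)$. From now on $N$ is an arbitrary dyadic number. Differentiating $|R_N|^h$ along the flow and using \eqref{Liouville}, we get
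\[
\E\sup_{t\le\theta^M}|R_N(u^M(t))|^h\le\|R_N\|_h^h+hT\e^h\|R_N\|_h^{h-1}\|\cL R_N\|_h .
\]
Since $(\kappa+2s)/h\le\kappa/2$, Proposition \ref{prop:energy} and \eqref{hyper} bound the $h$-th root of the right side by $C(1+T)h^3N^{-\kappa/2}$. The $L^h$ norm of $\int_0^{\theta^M}|Q_N(u^M(t))|\,dt$ obeys the same bound. Therefore
\begin{equation}\label{Xi}
\Xi^M:=\sum_NN^{\kappa/4}\sup_{t\le\theta^M}\big|E_N(u^M(t))-E_N(u^M(0))\big|
\quad\text{satisfies}\quad\|\Xi^M\|_h\lesssim(1+T)h^3 .
\end{equation}

\noindent$\bullet$ \textbf{Step 3: passage to the limit.}
Fix $\phi\in H^\sigma$, $\sigma>0$. Suppose that $\Xi^M\le K$ and $\theta^M\to\theta$ along a subsequence. For each $N$, the increment of $E_N$ converges uniformly on $[0,T]$, by \eqref{approx}. These increments add up to $\Sigma^M$, and the bound on $\Xi^M$ controls the tails of the sum. It follows that $\Sigma_N$ converges uniformly on $[0,\theta]$, and that
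\begin{equation}\label{limit}
\sup_{[0,\theta]}|\Sigma-\Sigma_N|\le KN^{-\kappa/4},\qquad\Sigma^M(\theta^M)\to\Sigma(\theta).
\end{equation}

Take $T=T_h$ and $K=C_2h^{\gamma+3}$ with $C_2$ large. By \eqref{hit}, \eqref{Xi} and Markov's inequality, the event $\{\tau^M<T_h,\ \Xi^M\le K\}$ has probability at least $1-2\e^{-h}$ for all large $M$. With at least the same probability, it occurs for infinitely many $M$. For such $\phi$, \eqref{limit} provides a time $\theta\le T_h$ with $\Sigma(\theta)=h$, and $|\Sigma-\Sigma_N|\le1$ on $[0,\theta]$ for $N\ge K^{4/\kappa}$.

By the Borel--Cantelli lemma, almost surely this holds for all large integers $h$. For a large real $h$, we apply it to $\lceil h\rceil+1$, and let $t_h$ be the first time at which $\Sigma=h$. Then $0<t_h<\theta\le T_*$, which proves the first part of the theorem.

\smallskip\noindent$\bullet$ \textbf{Step 4: proof of \eqref{onesided}.}
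Take $T=t$, and let $\phi$ belong to $\mathcal E_h=\{t<T_*,\ \sup_{[0,t]}\Sigma<h\}$. Along any subsequence on which $\Xi^M$ is bounded, \eqref{limit} forces $\theta^M=t$ eventually, and $\Sigma^M(t)\to\Sigma(t)$. Hence, for every $\delta>0$,
\[
\e^{-\Sigma(t)}\le\liminf_{M\to\infty}\big(\e^{-\Sigma^M(t)}+\delta\,\Xi^M\big)\quad\text{on }\mathcal E_h .
\]
We use Fatou's lemma, \eqref{Liouville} with $F=1$, and \eqref{Xi}. Letting $\delta\to0$ and then $h\to\infty$ gives $\E[\mathbf 1_{t<T_*}\e^{-\Sigma(t)}]\le1$, and \eqref{onesided} follows.
\end{proof}

\subsection{Growth of the density for $s>2$}\label{sec:rare}
\begin{proof}[Proof of Proposition \ref{prop:rare}]
Put the amplitude $b$ on the modes $(N,0),(0,N)$, and the amplitude $b'$ on $(0,0),(N,N)$. Up to a common phase rotation, the resonant part of \eqref{NLS} reduces to
\[
i\dot b=-|b|^2b+2\bar b\,b'^2,\qquad i\dot b'=-|b'|^2b'+2\bar b'b^2 .
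\]
This system has a solution with $|b|^2+|b'|^2=1$ along which $|b'|$ increases from $0$ to $1$, the slider of \cite{CKSTT}. Given a small $\delta>0$, choose a piece $[0,\tau]$ of it with $|b'(0)|\le\delta$ and $|b'(\tau)|\ge1-\delta$.

For large $t$, let $a=(\tau/t)^{1/2}$ and $N=\lfloor\eta/a\rfloor$, where $\eta=\eta(\Lambda)$ is small. Let $w$ solve \eqref{NLS} with the initial amplitudes $ab(0)$ and $ab'(0)$. The nonzero values of $\Omega$ are integers. So one normal form step and Gronwall's lemma in the Wiener algebra show that $w$ follows the rescaled resonant solution up to $O(a^3)$ on $[0,t]$, uniformly in $N$. Thus
\[
\|w\|_{L^\infty([0,t]\times\T^2)}\lesssim a,\qquad|w_{(N,N)}(t)|\ge(1-2\delta)a .
\]

Fix $\epsilon>0$ with $1+\epsilon<(s-1)^2$, and let $\mathcal C=\{\|r\|_{L^2}\le a^{1+\epsilon},\ \|r\|_{H^1}\le\eta\}$. Consider a solution $u=w+r$ with $r(0)\in\mathcal C$. Then $H[u]\le\Lambda$, and both $u$ and $w$ are bounded in $H^1$. Moreover,
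\[
\frac d{dt}\int|r|^2=2\Im\int(|u|^2-|w|^2)w\bar r\lesssim a^2\int|r|^2+a\int|r|^3 .
\]
By the Lipschitz dependence in the local theory of \cite{Bo93} and interpolation, for any small $\epsilon'>0$,
\[
\|r\|_{L^4([t_0,t_0+1]\times\T^2)}\lesssim\|r(t_0)\|_{H^{\epsilon'}}\lesssim\|r(t_0)\|_{L^2}^{1-\epsilon'}.
\]
Choose $\epsilon'$ with $(1+\frac\epsilon2)(1-3\epsilon')\ge1$. As long as $\|r\|_{L^2}\le a^{1+\epsilon/2}$, the quantity $\|r\|_{L^2}^2$ then grows at most by a factor $1+Ca^2$ per unit time. Hence $\|r(t)\|_{L^2}\le\e^{C\tau}a^{1+\epsilon}$. It follows that $\Phi_t$ maps $w(0)+\mathcal C$ into $\mathcal U=\{|u_{(N,N)}|\ge(1-3\delta)a\}$.

We now compare the two measures. Let $\ell=a^2N^{2s}\sim t^{s-1}$ and $K=Ca^{-(1+\epsilon)/(s-1)}$, with $C$ large. With probability at least $\frac12$, the part of $\phi^\omega$ with $|k|>K$ lies in $\frac12\mathcal C$. Requiring in addition that $|g_k|\le ca^{1+\epsilon}$ for $|k|\le K$, we find
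\[
\mu_s(\mathcal C)\ge\exp(-CK^2|\log a|)=\e^{-o(\ell)} .
\]
Since $\mathcal C$ is symmetric, the Cameron--Martin formula gives
\[
\mu_s(w(0)+\mathcal C)\ge\e^{-\|w(0)\|_{H^s}^2}\mu_s(\mathcal C)\ge\e^{-(2+2^s\delta^2+o(1))\ell}.
\]
On the other hand, $\mu_s(\mathcal U)\le\e^{-2^s(1-3\delta)^2\ell}$. By Cauchy--Schwarz,
\[
\|f_t\|_{L^2(d\mu_s)}\ge\frac{\mu_s(w(0)+\mathcal C)}{\mu_s(\mathcal U)^{1/2}}\ge\e^{(2^{s-1}-2-C\delta-o(1))\ell}.
\]
As $s>2$, we conclude by taking $\delta$ small.
\end{proof}

\appendix
\section{Moments under a change of density}

\begin{lem}\label{lem:moment}
Let $\mu$ and $\rho=f\mu$ be probability measures, with $\int f\log^4(\e+f)\,d\mu\le h^4$. Assume that $\|P\|_{L^q(d\mu)}\le\sum_iA_iq^{r_i}$ for all $q\ge2$, where $A_i\ge0$ and $0\le r_i\le4$. Then
\[
\int|P|\,d\rho\lesssim\sum_iA_ih^{r_i}.
\]
\end{lem}

\begin{proof}
For integers $q\ge2$, let $S_q=\{q-1\le\log(\e+f)<q\}$. On $S_q$ we have $f\le\e^q$. By H\"older's inequality and the bound $x^{1-1/q}\le\e x+\e^{1-q}$,
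\[
\int_{S_q}|P|\,d\rho\le\e\|P\|_{L^q(d\mu)}\,\rho(S_q)^{1-\frac1q}\lesssim\|P\|_{L^q(d\mu)}\big(\rho(S_q)+\e^{-q}\big).
\]
We sum over $q$. Since $h\ge1$, for $0\le r\le4$ we have $\sum_qq^r\rho(S_q)\le\int(1+\log(\e+f))^r\,d\rho\lesssim h^r$.
\end{proof}

\end{document}
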